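\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\title{Sharp exponents for matrices with few distinct entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\one}{\mathbf{1}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\wid}{width}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}
\maketitle

\begin{abstract}
Let $N(r,L)$ be the largest size of a square matrix of rank at most $r$ that has zeros on the diagonal and elements of $L$ elsewhere. If $0\notin L$, the polynomial method gives $N(r,L)=O(r^{\abs L})$. We prove that over a prime field this is the correct order of magnitude for every $L$. This was known for $\abs L\leq 3$.

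The construction also shows that the exponent in the modular Frankl--Wilson theorem is best possible for every prime and every set of residues, and it determines the exponent for every squarefree modulus. Over an arbitrary field, we place the exponent of $N(r,L)$ between two algebraic invariants of $L$, and characterize the sets of quadratic growth.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation}
Many bounds in extremal combinatorics come down to a single statement about matrices. Let $L$ be a non-empty finite set of non-zero elements of a field. A square matrix is an \emph{$L$-matrix} if its diagonal is zero and its other entries lie in $L$. Following Bukh \cite{bukh}, we write $N(r,L)$ for the largest size of an $L$-matrix of rank at most $r$. Applying the polynomial $\prod_{\alpha\in L}(x-\alpha)$ to every entry turns an $L$-matrix into a non-zero multiple of the identity. This gives \cite[Proposition~1]{bukh}
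\begin{equation}\label{eq:basic}
  N(r,L)=O(r^{\abs L}).
\end{equation}

The best-known result of this type is the theorem of Frankl and Wilson \cite{fw}. Let $p$ be a prime, let $L\subset\F_p$, and suppose $k\bmod p\notin L$. If $\mathcal F$ is a family of $k$-element subsets of $[r]$, and $\abs{A\cap B}\bmod p\in L$ for all distinct $A,B\in\mathcal F$, then for large $r$
\begin{equation}\label{eq:fw}
  \abs{\mathcal F}\leq\binom{r}{\abs L}.
\end{equation}

How much does this argument lose? Over $\Q$ it often gives the wrong exponent, because one can first reduce modulo a prime at which some elements of $L$ collide. Over $\F_p$ no such reduction is available. Nevertheless, for $\abs L\geq4$ matching constructions were known only for special sets $L$. We show that both \eqref{eq:basic} and \eqref{eq:fw} have the right exponent for all $L\subset\F_p$.

\subsection{General remarks on lower bounds}
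The classical examples come from subsets and from subspaces of a finite vector space. Their intersection sizes form arithmetic or geometric progressions. Some such structure is unavoidable if the intersection sizes are prescribed as integers: Deza, Erd\H os and Frankl \cite{def} showed that a $k$-uniform family of size $\Omega(r^{\abs L})$ then requires a chain of divisibility conditions.

A \emph{primitive linear relation} on $L$ is a relation $\sum A_\alpha\alpha=0$ with integer coefficients whose sum is $1$. Bukh \cite[Theorem~3]{bukh} proved that $N(r,L)=O(r)$ if there is no such relation, and that $N(r,L)=\Omega(r^{3/2})$ if there is one. Building on Babai and Frankl \cite{bf}, he obtained the exponent $2$ when $\abs L=2$ or $L\subset\Z$, and conjectured it in general. He later asked whether $N(r,L)=\Omega(r^3)$ for all three-element sets $L\subset\F_p$. Rakhmonov and Yip \cite{ry} recently answered this affirmatively, using point sets in finite projective planes whose line intersections are prescribed modulo $p$. As far as I know, $\Omega(r^3)$ has been the best lower bound valid for all larger subsets of $\F_p$.

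Our matrices have the same general shape as those of \cite[Section~5]{bukh} and \cite{ry}. The entry at $(x,y)$ is a weighted count of the subspaces, from a fixed list, that contain $x-y$. Configurations of subspaces were used earlier for set systems by Frankl \cite{frankl}, and the connection between designs and exponents is a theme of the work of Frankl and F\"uredi surveyed in \cite{furedi}. The new ingredient is the way the list is produced. We do not look for a special finite geometry. We enlarge the ambient space in small steps, extend the subspaces generically, and repair the wrong values that this creates.

\section{Statement of results}
Implicit constants may depend on everything except $r$.

\subsection{Prime fields}
\begin{theorem}[Proof is in Section~\ref{sec:proofs}]\label{thm:prime}
For every prime $p$ and every non-empty set $L\subset\F_p\setminus\{0\}$,
\[
  N(r,L)=\Theta(r^{\abs L}).
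\]
The lower bound is attained by symmetric matrices.
\end{theorem}

\subsection{Set systems}
For $L\subset\Z/m\Z$, let $T_m(r,k,L)$ be the largest size of a family of $k$-element subsets of $[r]$ in which the intersection size of any two distinct members lies in $L$ modulo $m$.

\begin{theorem}[Proof is in Section~\ref{sec:proofs}]\label{thm:fw}
Let $p$ be a prime, let $L\subset\F_p$ be non-empty, and let $\mu\in\F_p\setminus L$. For every sufficiently large $k\equiv\mu\pmod p$,
\[
  T_p(r,k,L)=\Theta(r^{\abs L}).
\]
\end{theorem}

For a composite modulus $m$, one can apply \eqref{eq:fw} modulo any prime factor of $m$ that separates $k$ from $L$. If $m$ is squarefree, nothing else restricts the exponent.

\begin{theorem}[Proof is in Section~\ref{sec:proofs}]\label{thm:squarefree}
Let $m$ be squarefree, let $L\subset\Z/m\Z$ be non-empty, and let $\mu\in(\Z/m\Z)\setminus L$. Call a prime $p\mid m$ \emph{separating} if $\mu\bmod p\notin L\bmod p$.
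\begin{enumerate}
\item Suppose there is a separating prime, and let $D$ be the least value of $\abs{L\bmod p}$ over all such primes. Then $T_m(r,k,L)=\Theta(r^D)$ for every sufficiently large $k\equiv\mu\pmod m$.
\item If there is no separating prime, then for every $D$ we have $T_m(r,k,L)=\Omega(r^D)$ for every sufficiently large $k\equiv\mu\pmod m$.
\end{enumerate}
\end{theorem}

Superpolynomial families modulo $6$ were discovered by Grolmusz \cite{grolmusz}, with $\mu=0$ and $L=\{1,3,4\}$. His families are far larger than ours. However, part (b) covers every $L$ that \eqref{eq:fw} does not exclude. For instance, the two residues $\{3,4\}$ already suffice.

\subsection{Arbitrary fields}
Let $\Lambda$ be a finitely generated abelian group. For a function $P$ on $\Lambda$, put $\Delta_hP(x)=P(x+h)-P(x)$. A function $P\colon\Lambda\to\Q/\Z$ is a \emph{polynomial of degree at most $d$} if $\Delta_{h_0}\dotsb\Delta_{h_d}P=0$ for all $h_0,\dotsc,h_d\in\Lambda$. For $L\subset\Lambda\setminus\{0\}$ define
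\begin{align*}
 d_-(L)&=\text{the least degree of a non-zero polynomial that vanishes on }L,\\
 d_+(L)&=\text{the least degree of a polynomial that vanishes on }L\text{ but not at }0.
\end{align*}
Either is $\infty$ if there is no such polynomial. When $L$ is a finite subset of a field, we take $\Lambda$ to be the additive group generated by $L$. Then $1\leq d_-(L)\leq d_+(L)\leq\abs L$. The last inequality is witnessed by a product of affine functions, divided by a suitable prime.

\begin{theorem}[Proof is in Section~\ref{sec:proofs}]\label{thm:general}
For every non-empty finite set $L$ of non-zero elements of a field,
\[
  N(r,L)=\Omega(r^{d_-(L)})\qquad\text{and}\qquad N(r,L)=O(r^{d_+(L)}).
\]
If $d_-(L)<d_+(L)$, then $N(r,L)=\Omega(r^{d_-(L)+\varepsilon})$ for some $\varepsilon=\varepsilon(L)>0$. The lower bounds are attained by symmetric matrices.
\end{theorem}

Thus the order of $N(r,L)$ is determined whenever the two invariants agree. For example, $N(r,\{1,2,4,9\})=\Theta(r^3)$ over $\Q$. Indeed, $(x-1)(x-2)(x-4)/7$ shows that $d_+\leq3$. Also $d_-\geq3$, because the vectors $(1,x,\binom x2)$ have determinant $3$ for $x=1,2,4$ and determinant $28$ for $x=1,2,9$, and so span $\Z^3$. The invariants also agree for typical subsets of finite fields of large characteristic.

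\begin{corollary}[Proof is in Section~\ref{sec:proofs}]\label{cor:typical}
Fix positive integers $b$ and $k$, and let $d$ be the least integer with $\binom{b+d}{b}>k$. The proportion of $k$-element sets $L\subset\F_{p^b}\setminus\{0\}$ with $N(r,L)=\Theta(r^d)$ tends to $1$ as $p\to\infty$.
\end{corollary}

The condition $d_+(L)=1$ says that $L$ has no primitive linear relation. So the next result takes Bukh's classification of linear growth one level higher. It contains the quadratic lower bound that he conjectured.

\begin{corollary}[Proof is in Section~\ref{sec:proofs}]\label{cor:quadratic}
Over any field, $N(r,L)=\Theta(r^2)$ if and only if $d_+(L)=2$. If $d_+(L)\geq3$, then $N(r,L)=\Omega(r^{2+\varepsilon})$ for some $\varepsilon>0$.
\end{corollary}

\section{Upper bounds}\label{sec:upper}
The following is a form of the standard polynomial argument. For related uses of separating polynomials modulo prime powers, see \cite{bfks}. We use Newton's expansion: a polynomial $\Z^b\to\Q/\Z$ of degree at most $d$ equals $\sum_{\abs\nu\leq d}\theta_\nu\binom x\nu$, where $\binom x\nu=\prod_i\binom{x_i}{\nu_i}$ and $\theta_\nu$ is its $\nu$-th difference at $0$.

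\begin{lemma}\label{lem:upper}
$N(r,L)=O(r^{d_+(L)})$.
\end{lemma}
\begin{proof}
Let $F_0$ be the prime subfield. Let $\lambda_1,\dotsc,\lambda_b$ be a basis of $\Lambda$ over $\Z$ in characteristic zero, and over $F_0$ otherwise. Write an $L$-matrix $M$ of size $n$ and rank at most $r$ as $M=\sum\lambda_iM_i$, with $M_i$ over $\Z$ or $F_0$ respectively.

Choose at most $r$ columns that span the column space of $M$. A row vector over $F_0$ that annihilates these columns in every $M_i$ annihilates $M$. It then annihilates every $M_i$, because the $\lambda_i$ are independent over $F_0$. So each $M_i$ has rank at most $br$. In positive characteristic, lift the two factors in a rank factorization of $M_i$ to $\Z$. In both cases we obtain $M=\sum\lambda_iM_i$ with integer matrices $M_i$ of rational rank at most $br$.

Let $P$ be a polynomial of degree $d=d_+(L)$ that vanishes on $L$ but not at $0$. By Newton's expansion, $P(\sum x_i\lambda_i)\equiv Q(x)\pmod 1$ for a rational polynomial $Q$ of degree at most $d$. Rank is submultiplicative under entrywise products, so the matrix obtained by applying $Q$ entrywise to $(M_1,\dotsc,M_b)$ has rank $O(r^d)$. This matrix is an integer matrix plus $\theta I$, with $\theta\in\Q\setminus\Z$. It is non-singular because $-\theta$ is not an algebraic integer. Hence $n=O(r^d)$.
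\end{proof}

\section{Constructions}\label{sec:constr}
\subsection{Construction toolkit}
All vector spaces in this section are finite-dimensional spaces over $\Q$, whatever field the matrices are to live in. A function $f$ from a space $V$ to an abelian group is \emph{constructible} if it is a finite sum $\sum c_l\one_{W_l}$, where the $W_l$ are linear subspaces. A space is not a finite union of proper subspaces, so this expression is unique if the $W_l$ are distinct and the $c_l$ are non-zero. Let $\wid f$ be the largest codimension of a subspace in that expression, with $\wid 0=0$. Let $\chi(f)$ be the coefficient of $\one_{\{0\}}$. We use the following facts without comment.
\begin{itemize}
\item The width of a product is at most the sum of the widths. Pulling back along a linear map does not increase the width. If $\wid f<\dim V$, then $\chi(f)=0$.
\item Suppose $f(z)$ is determined by which of $W_1,\dotsc,W_n$ contain $z$. By inclusion--exclusion, $f$ is constructible and $\wid f\leq\codim\bigcap W_l$. In particular, any function of a constructible function is constructible.
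\item Extending a function by zero from a subspace $B$ to $V$ increases its width by at most $\codim B$, and preserves $\chi$.
\end{itemize}

The \emph{$t$-fold blow-up} replaces $V$ by $V^t$, every subspace $W$ by $W^t$, and $f=\sum c_l\one_{W_l}$ by $f^{(t)}=\sum c_l\one_{W_l^t}$. It multiplies dimensions and widths by $t$, and preserves $\chi$. Given $(z_1,\dotsc,z_t)\neq0$ and finitely many subspaces, a generic $z$ in the span of the $z_i$ is non-zero and lies in exactly those subspaces that contain all the $z_i$. For such a $z$ we have $f^{(t)}(z_1,\dotsc,z_t)=f(z)$. So the blow-up has the same value at the origin, and takes no new values away from it. Also $(G\circ f)^{(t)}=G\circ f^{(t)}$ for every map $G$. When we blow up, we multiply the width parameter $s$ by $t$ too, and keep the old names for all objects.

The aim of this section is the following result.

\begin{theorem}\label{thm:constr}
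Let $\Lambda$ be a finitely generated abelian group, let $L\subset\Lambda\setminus\{0\}$, and let $d$ be an integer with $1\leq d\leq d_-(L)$. There are an integer $s\geq1$, a space $V$ of dimension $ds$, and a constructible $f\colon V\to\Lambda$ such that
\[
 \wid f\leq s,\qquad f(0)=0,\qquad f(z)\in L\text{ for all }z\neq0.
\]
If $d=d_-(L)<d_+(L)$, then there is such an $f$ with $\wid f<s$.
\end{theorem}

Such functions give matrices and set systems as in \cite{bukh}.

\begin{lemma}\label{lem:matrices}
Let $f$ be constructible on $\Q^n$, with $\wid f\leq s$ and $s\geq1$. Suppose $f(z)\in L$ for all $z\neq0$, and $f(0)\notin L$.
\begin{enumerate}
\item If $f$ takes values in a field and $f(0)=0$, then there are symmetric $L$-matrices of rank at most $r$ and size $\Omega(r^{n/s})$.
\item If $f$ takes values in $\Z/m\Z$, then $T_m(r,k,L)=\Omega(r^{n/s})$ for every sufficiently large $k\equiv f(0)\pmod m$.
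\end{enumerate}
\end{lemma}
\begin{proof}
A subspace $W$ of codimension at most $s$ is the kernel of an integer matrix with $s$ rows. So the box $[q]^n$ meets $O(q^s)$ cosets of $W$, and the matrix $(\one_W(x-y))_{x,y\in[q]^n}$ has $O(q^s)$ distinct rows. Hence the symmetric $L$-matrix $(f(x-y))_{x,y\in[q]^n}$ has rank $O(q^s)$. Taking $q$ of order $r^{1/s}$ proves (a).

For (b), write $f=\sum_{l=1}^k\one_{W_l}$ with $\codim W_l\leq s$, allowing repetitions. Adding $m$ copies of the whole space at a time, we can do so for every large $k\equiv f(0)$. For $x\in[q]^n$ put $A_x=\{(l,x+W_l):1\leq l\leq k\}$. These $k$-element sets lie in a ground set of size $O(q^s)$, and $\abs{A_x\cap A_y}\equiv f(x-y)$. They are distinct because $f(0)\notin L$.
\end{proof}

It is convenient to work in a free abelian group. A \emph{measure} is a finitely supported function $\sigma\colon\Z^b\to\Z$. We write $\sigma(G)=\sum_x\sigma(x)G(x)$, and $\delta_x$ for the unit mass at $x$. A measure has \emph{order $j$} if $\sigma(G)=0$ for all rational polynomials $G$ of degree less than $j$. A subset of $\Z^b$ is \emph{$j$-dense} if every measure differs from a measure supported on that subset by a measure of order $j+1$.

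\begin{lemma}\label{lem:lift}
Let $\pi\colon\Z^b\to\Lambda$ be a surjective homomorphism. Then $\pi^{-1}(L)$ is $j$-dense for all $j<d_-(L)$. If $d=d_-(L)<d_+(L)$, then $\delta_0$ differs from a measure supported on $\pi^{-1}(L)$ by a measure of order $d+1$.
\end{lemma}
\begin{proof}
First, every polynomial $P\colon\Z^b\to\Q/\Z$ of degree at most $d_-(L)$ that vanishes on $\pi^{-1}(L)$ factors through $\pi$. We use induction on the degree. For $h\in\ker\pi$, the polynomial $\Delta_hP$ has smaller degree and vanishes on $\pi^{-1}(L)$. So it descends to a polynomial on $\Lambda$ of degree less than $d_-(L)$ that vanishes on $L$. Hence $\Delta_hP=0$, as required.

Let $H$ be the group of measures modulo those of order $j+1$. Suppose the class of a measure $\sigma$ is outside the subgroup generated by the $\delta_x$ with $x\in\pi^{-1}(L)$. Then some homomorphism $\phi\colon H\to\Q/\Z$ vanishes on that subgroup but not on $\sigma$. The function $P(x)=\phi(\delta_x)$ is non-zero and vanishes on $\pi^{-1}(L)$. It is a polynomial of degree at most $j$, since $(j+1)$-fold differences are measures of order $j+1$. By the first paragraph this is impossible for $j<d_-(L)$. It is also impossible for $j=d_-(L)<d_+(L)$ and $\sigma=\delta_0$.
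\end{proof}

\subsection{Models and flexible sets}
From here until the proof of Theorem~\ref{thm:constr}, $L$ is a non-empty, possibly infinite, subset of $\Z^b$. The letter $G$ denotes an arbitrary function $\Z^b\to\Q$.

A \emph{model} is a constructible function $f\colon V\to\Z^b$, with $V\neq0$, such that $f(z)\in L$ for all $z\neq0$. Its \emph{census} is the measure $\sigma_f(x)=\chi(\one_{\{f=x\}})$, so that
\[
  \sigma_f(G)=\chi(G\circ f).
\]
Two models are \emph{equivalent} if they have the same value at the origin and the same census. A model is equivalent to its blow-ups.

A \emph{unit} is a standard basis vector of $\Z^b$ or its negative. An \emph{$s$-term} is a function $c\one_W$, where $c$ is a unit and $\codim W\leq s$. Every constructible function $V\to\Z^b$ of width at most $s$ is a sum of $s$-terms.

We call $L$ \emph{$j$-flexible}, with constant $\gamma\in(0,1]$, if the following holds for all sufficiently large $s$. Whenever $\Phi$ is a sum of $i\leq j$ many $s$-terms on a space $V$, there is a constructible $h\colon V\to L$ with
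\[
  \wid(h-\Phi)\leq(1-\gamma)s\qquad\text{and}\qquad\wid(G\circ h)\leq is\text{ for all }G.
\]
Note that $h$ takes values in $L$ everywhere, including the origin. A $j$-flexible set is $(j-1)$-flexible. Every non-empty $L$ is $0$-flexible, with $h$ constant.

The plan is to increase the ratio $\dim V/s$ of a model of width at most $s$. If $L$ is $(j-1)$-flexible, we can raise the ratio from anything above $j-1$ up to $j$ (Proposition~\ref{prop:grow}). At ratio $j$ there is an obstruction, which is a signed count of the $j$-tuples of subspaces that meet only at the origin. The census determines this count. If the count is zero, we pair the tuples off and pass the ratio $j$. If exactly one tuple is left unpaired, the same construction proves $j$-flexibility instead (Proposition~\ref{prop:cross}).

Flexibility is always used through the next lemma.

\begin{lemma}\label{lem:patch}
Let $L$ be $(j-1)$-flexible with constant $\gamma$, and let $s$ be large. Let $\Phi\colon V\to\Z^b$ be constructible. Let $X\subset V$ be a disjoint union of finitely many \emph{cells}, whose indicator functions have width at most $a$. Suppose that on each cell $\Phi$ agrees with a sum of at most $j-1$ many $s$-terms. Then there is a constructible $h\colon V\to L$ with
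\[
 \wid\bigl(\one_X(h-\Phi)\bigr)\leq a+(1-\gamma)s,\qquad \wid\bigl(\one_X\cdot(G\circ h)\bigr)\leq a+(j-1)s\text{ for all }G.
\]
\end{lemma}
\begin{proof}
For a cell $C$, let $\Phi_C$ be the corresponding sum, and let $h_C$ be the function that flexibility provides for $\Phi_C$. Put $h=h_C$ on $C$, and let $h$ be constant outside $X$. The two functions in question are $\sum_C\one_C(h_C-\Phi_C)$ and $\sum_C\one_C\cdot(G\circ h_C)$.
\end{proof}

\subsection{Reaching an integer ratio}
\begin{lemma}\label{lem:generic}
Let $B\subset V$, and let $U_1,\dotsc,U_n$ be subspaces of $B$ whose codimensions in $B$ are at most $s_1,\dotsc,s_n$. There are subspaces $W_l\subset V$ with $W_l\cap B=U_l$ and $\codim W_l\leq s_l$ such that, for every non-empty $\tau\subset[n]$,
\[
  \sum_{l\in\tau}s_l+\dim\bigcap_{l\in\tau}U_l\geq\dim V\qquad\text{implies}\qquad\bigcap_{l\in\tau}W_l\subset B.
\]
\end{lemma}
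\begin{proof}
Write $V=B\oplus A$, and $U_l=\ker\phi_l$ with $\phi_l\colon B\to\Q^{s_l}$. Choose generic linear maps $\psi_l\colon A\to\Q^{s_l}$, and put $W_l=\{(z,a):\phi_l(z)+\psi_l(a)=0\}$. If $\tau$ satisfies the inequality, the cokernel of $(\phi_l)_{l\in\tau}$ has dimension at least $\dim A$. By genericity, $(\psi_l)_{l\in\tau}$ maps $A$ injectively into this cokernel. So $a=0$ at every point of $\bigcap_{l\in\tau}W_l$.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $L$ be $(j-1)$-flexible with constant $\gamma$. Let $f$ be a model on a subspace $B\subset V$, and let $\Phi=\sum_{l=1}^nc_l\one_{W_l}$ be a sum of $s$-terms on $V$. Suppose that
\begin{enumerate}
\item $\bigcap_{l\in\tau}W_l\subset B$ for every $j$-element set $\tau\subset[n]$;
\item $\dim B>(j-1)s$ and $\codim B<\gamma s$;
\item $\wid(f-\Phi|_B)+\codim B<s$.
\end{enumerate}
Then, after a blow-up, $f$ extends to an equivalent model $f'$ on $V$ with $\wid(f'-\Phi)<s$.
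\end{lemma}
\begin{proof}
Put $K=j\binom nj$. Blow-ups preserve the hypotheses and do not change $K$. So we may assume that $s$ is large, that $\dim B>(j-1)s+K$, and that $\codim B+K<\gamma s$.

Let $a_1,a_2,\dotsc$ be independent linear forms that define $B$. By (a), for every $i$ and every $j$-element set $\tau$ we can write
\[
  a_i=\sum_{l\in\tau}\lambda_{i,\tau,l},\qquad\text{where the linear form }\lambda_{i,\tau,l}\text{ vanishes on }W_l.
\]
Partition $X=V\setminus B$ into cells according to the least $i$ with $a_i(z)\neq0$, and according to which of the $K$ forms $\lambda_{i,\tau,l}$ with this $i$ vanish at $z$. The indicator function of a cell has width at most $\codim B+K$. For each cell and each $\tau$, some $\lambda_{i,\tau,l}$ is non-zero throughout the cell, and then the cell misses $W_l$. So a cell meets $W_l$ for at most $j-1$ indices $l$.

Take $h$ from Lemma~\ref{lem:patch}. Put $f'=f$ on $B$ and $f'=h$ on $X$. Then $f'$ is a model. The function $\one_B(f'-\Phi)$ has width less than $s$ by (c), and $\one_X(f'-\Phi)$ has width at most $\codim B+K+(1-\gamma)s<s$. Finally, $\one_X\cdot(G\circ f')$ has width at most $\codim B+K+(j-1)s<\dim V$. It thus contributes nothing to $\chi$, and so $\chi(G\circ f')=\chi(G\circ f)$.
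\end{proof}

\begin{proposition}\label{prop:grow}
Let $L$ be $(j-1)$-flexible. Let $f$ be a model on $B$ with $\wid f\leq s$ and $(j-1)s<\dim B\leq js$. Then, for some $s'$, there is an equivalent model of width at most $s'$ on a space of dimension $js'$.
\end{proposition}
\begin{proof}
Blow up so that $\gamma s\geq4$. Let $V\supset B$ be a space in which $B$ has codimension $\min(js-\dim B,\lfloor\gamma s/2\rfloor)$. Write $f=\sum c_l\one_{U_l}$ as a sum of $s$-terms, and apply Lemma~\ref{lem:generic} with all $s_l=s$. As $js\geq\dim V$, any $j$ of the resulting $W_l$ meet inside $B$. So Lemma~\ref{lem:extend} applies to $\Phi=\sum c_l\one_{W_l}$, which agrees with $f$ on $B$. It gives an equivalent model of width at most $s$ on $V$. The ratio of the dimension to $s$ has either reached $j$ or grown by at least $\gamma/4$. Repeating this finitely many times completes the proof.
\end{proof}

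\subsection{Domino tilings}
In this subsection $\dim V=js$, where $j\geq1$ and $s\geq2$. A \emph{system} is a finite set $\Omega$ in which each element $x$ carries a subspace $W_x\subset V$ of codimension exactly $s$ and a unit $c_x$, called its \emph{label}. Different elements may carry the same subspace. For $S\subset\Omega$, put $\Phi_S=\sum_{x\in S}c_x\one_{W_x}$.

A $j$-element set $\tau\subset\Omega$ is \emph{transversal} if $\bigcap_{x\in\tau}W_x=0$. Its \emph{weight} is $\prod_{x\in\tau}\langle c_x,y\rangle$, which is a signed monomial in the variables $y=(y_1,\dotsc,y_b)$. The \emph{charge} of $\Omega$ is the sum of the weights of its transversal sets.

Two subspaces of codimension $s$ are \emph{adjacent} if they lie in a common subspace of codimension $s-1$; they may be equal. A \emph{domino} is a $(j+1)$-element set $\{x,x'\}\cup Y$ such that $c_{x'}=-c_x$, the subspaces $W_x$ and $W_{x'}$ are adjacent, and both $\{x\}\cup Y$ and $\{x'\}\cup Y$ are transversal. These two sets have opposite weights. They are the only transversal subsets of the domino, since $\codim(W_x\cap W_{x'})\leq s+1<2s$.

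A \emph{tiling} is a family of dominoes such that no transversal set lies in two of them. A transversal set that lies in none is a \emph{hole}. An \emph{enlargement} of $\Omega$ is obtained by repeatedly adding two elements with the same subspace and opposite labels. This changes neither $\Phi_\Omega$ nor the charge.

\begin{lemma}\label{lem:tiling}
If $\Omega$ has charge $0$, then some enlargement of it has a tiling without holes. If $\Omega$ has charge $\prod_{i=1}^j\langle c_i,y\rangle$ for units $c_1,\dotsc,c_j$, then some enlargement has a tiling with exactly one hole, and the labels of this hole are $c_1,\dotsc,c_j$.
\end{lemma}
\begin{proof}
We start with the empty tiling, and modify the system and the tiling by the following moves. At all times the weights of the holes add up to the charge.

\emph{Inserting a pair.} Add elements $u,u'$ with a common subspace $W$ and opposite labels. The new transversal sets come in pairs $\{u\}\cup Y$ and $\{u'\}\cup Y$. Add all the corresponding dominoes $\{u,u'\}\cup Y$ to the tiling. The holes do not change.

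\emph{Sliding a hole.} Let $\{x\}\cup Y$ be a hole. Let $W$ be adjacent to $W_x$, with $W\cap\bigcap_{v\in Y}W_v=0$. Insert a pair $u,u'$ at $W$ with $c_u=c_x$, and replace the domino $\{u,u'\}\cup Y$ by $\{x,u'\}\cup Y$. The hole becomes $\{u\}\cup Y$, and the other holes are unaffected. One inserted pair can serve two holes $\{x_1\}\cup Y_1$ and $\{x_2\}\cup Y_2$ at once, provided that $x_1$ and $x_2$ have the same subspace and label, and $Y_1\neq Y_2$.

The subspaces of an ordered transversal set are defined by the $j$ consecutive blocks, of $s$ forms each, of an ordered basis of $V^*$. Any ordered basis can be turned into any other by elementary operations. Each operation changes one form, and so replaces one subspace by an adjacent one. Hence we can slide an ordered hole to any ordered $j$-tuple of subspaces of codimension $s$ with zero intersection, keeping its labels.

\emph{Cancelling two holes.} Suppose two holes have labels $(a_1,a_2,\dotsc,a_j)$ and $(-a_1,a_2,\dotsc,a_j)$. Slide both to the same tuple of subspaces $(W_1,\dotsc,W_j)$. Their first elements are distinct, and neither belongs to the other hole. So, for $i=2,\dotsc,j$ in turn, we can slide both $i$-th elements onto one new element at $W_i$. The two holes now differ only in their first elements. Their union is a domino, which we add to the tiling.

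\emph{Creating two holes.} Conversely, choose $(W_1,\dotsc,W_j)$ with zero intersection, and insert a pair with labels $\pm a_i$ at $W_i$ for $i=j,\dotsc,1$ in turn. Discarding one of the dominoes from the last insertion creates two holes with labels $(\pm a_1,a_2,\dotsc,a_j)$.

The ordering of a hole is arbitrary, so the last two moves apply in any position. They let us change the signs of any two labels of a hole. Indeed, given a hole with labels $(a_1,a_2,\dotsc)$, create holes with labels $(-a_1,a_2,\dotsc)$ and $(-a_1,-a_2,\dotsc)$, and cancel the first of them against the given hole. Therefore the labels of a hole can be replaced by any labels of the same weight, and any two holes of opposite weights can be cancelled. Cancel such pairs as long as possible. The remaining weights are signed monomials, no two of them opposite, whose sum is the charge. The lemma follows.
\end{proof}

The reason for using dominoes is that, although a domino has $j+1$ terms, it behaves locally like a sum of $j-1$ terms.

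\begin{lemma}\label{lem:domino}
Let $L$ be $(j-1)$-flexible, and let $s$ be large. Let $S$ be a subset of a domino, possibly the whole domino, and suppose that $S$ is not a transversal set. Then there is a constructible $h_S\colon V\to L$ with $\wid(h_S-\Phi_S)<s$ and $\wid(G\circ h_S)<\dim V$ for all $G$.
\end{lemma}
\begin{proof}
Let the domino be $\{x,x'\}\cup Y$. Write $W_x=Z\cap\ker\psi$ and $W_{x'}=Z\cap\ker\psi'$, where $\codim Z=s-1$ and $\psi,\psi'$ are linear forms. By transversality, $Z\cap\bigcap_{v\in Y}W_v$ is a line on which neither $\psi$ nor $\psi'$ vanishes. Rescale $\psi'$ so that $\psi-\psi'$ vanishes on this line. After adding to $\psi'$ a form that vanishes on $Z$, we have
\[
  \psi-\psi'=\sum_{v\in Y}\lambda_v,\qquad\text{where the linear form }\lambda_v\text{ vanishes on }W_v.
\]
Partition $V$ into cells according to which of the $j+1$ forms $\psi,\psi',\lambda_v$ vanish.

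On each cell, $\one_{W_x}$ agrees with $\one_Z$ or with $0$, and so does $\one_{W_{x'}}$. Hence the part of $\Phi_S$ that comes from $S\cap\{x,x'\}$ agrees with $0$ or with a single $s$-term $\pm c_x\one_Z$. So $\Phi_S$ agrees on the cell with a sum of at most $j-1$ terms if $Y\not\subset S$, and also if $S=Y$. The only remaining case is that $S$ is the whole domino. If some $\lambda_v$ is non-zero on the cell, then the term of $v$ vanishes there. Otherwise $\psi=\psi'$ on the cell, and the terms of $x$ and $x'$ cancel. Again at most $j-1$ terms remain. Apply Lemma~\ref{lem:patch} with $X=V$ and $a=j+1$.
\end{proof}

\subsection{Passing an integer ratio}
Let $f$ be a model on $V$ with $\wid f\leq s$ and $\dim V=js$. Write
\begin{equation}\label{eq:top}
  f=\Phi_\Omega+f_0,\qquad\wid f_0<s,
\end{equation}
for a system $\Omega$, and let $\kappa$ be the charge of $\Omega$. Expand $\langle f,y\rangle^j$ into products of $j$ indicator functions. Such a product equals $\one_{\{0\}}$ exactly when its factors come from a transversal set. Therefore
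\begin{equation}\label{eq:charge}
  j!\,\kappa(y)=\chi\bigl(\langle f,y\rangle^j\bigr)=\sigma_f\bigl(\langle\,\cdot\,,y\rangle^j\bigr).
\end{equation}
So $\kappa$ depends only on the census. We call it the charge of $f$.

\begin{proposition}\label{prop:cross}
Let $L$ be $(j-1)$-flexible. Let $f$ be a model on $V$ with $\wid f\leq s$ and $\dim V=js$, and let $\kappa$ be its charge.
\begin{enumerate}
\item If $\kappa=0$, then, for some $s'$, there is an equivalent model of width less than $s'$ on a space of dimension $js'$.
\item If $\kappa=\prod_{i=1}^j\langle c_i,y\rangle$ for units $c_i$, then, for some $s'$, there is an equivalent model $f'$ on $(\Q^{s'})^j$ such that
\[
  f'(z_1,\dotsc,z_j)-\sum_{i=1}^jc_i\one_{\{z_i=0\}}
\]
has width less than $s'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Blow up so that $s$ is large. By Lemma~\ref{lem:tiling}, we may assume that the system $\Omega$ in \eqref{eq:top} has a tiling $\mathcal D$, with no hole in case (a) and with one hole labelled $c_1,\dotsc,c_j$ in case (b). Put $n=\abs{\mathcal D}$. An intersection $S$ of one or more dominoes of $\mathcal D$ is never a transversal set, so Lemma~\ref{lem:domino} provides $h_S$.

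Now blow up everything $t$-fold, where $t$ is large in terms of $j$, $n$ and $\gamma$. We keep the combinatorial data $\Omega$ and $\mathcal D$. After the blow-up, $f_0$ and all the functions $h_S-\Phi_S$ have width at most $s-t$. Also, the subspaces of any non-transversal $j$-element set meet in dimension at least $t\geq j$.

\smallskip\textbf{Step 1: making the subspaces of each domino meet.}
Let $E=(\Q^j)^{\mathcal D}$, with elements $u=(u_D)_{D\in\mathcal D}$, and let $B=V\oplus E$. For $x\in\Omega$ put
\[
 E_x=\{u: u_D=0\text{ whenever }x\notin D\},\qquad U_x=W_x\oplus E_x.
\]
For $u\neq0$, the set $S(u)=\{x:u\in E_x\}$ is the intersection of the dominoes $D$ with $u_D\neq0$. Define
\[
 f_1(z,u)=\begin{cases}f(z)&\text{if }u=0,\\ h_{S(u)}(z)&\text{if }u\neq0.\end{cases}
\]
This is a model on $B$. For each $S$, the indicator function of $\{u\neq0,\ S(u)=S\}$ has width at most $\dim E=jn$. Since $\wid(G\circ h_S)<\dim V$, the part of $G\circ f_1$ with $u\neq0$ has width less than $\dim B$. So $f_1$ is equivalent to $f$. The function $f_1-\sum_xc_x\one_{U_x}$ equals $f_0(z)$ for $u=0$, and $(h_{S(u)}-\Phi_{S(u)})(z)$ for $u\neq0$. Hence
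\begin{equation}\label{eq:slack}
  \wid\Bigl(f_1-\sum_{x\in\Omega}c_x\one_{U_x}\Bigr)\leq s-t+jn.
\end{equation}

Let $\tau\subset\Omega$ be a $j$-element set other than the hole. Then
\begin{equation}\label{eq:meet}
  \dim\bigcap_{x\in\tau}U_x\geq j.
\end{equation}
If $\tau$ is not transversal, this already holds inside $V$. Otherwise $\tau$ lies in a domino $D$, and the intersection contains the copy of $\Q^j$ indexed by $D$. For the hole, on the other hand, the intersection is zero.

\smallskip\textbf{Step 2: extending generically.}
Put $s'=s+jn+1$, and let $V'\supset B$ have dimension $js'$. The codimension of $B$ in $V'$ is $j(jn+1)-jn$, which does not depend on $t$. Put $s_x=s'$ if $x$ belongs to the hole, and $s_x=s'-1$ otherwise. Each $U_x$ has codimension at most $s+jn\leq s_x$ in $B$. Let $W'_x\subset V'$ be the subspaces given by Lemma~\ref{lem:generic}.

Every $j$-element set $\tau$ satisfies the inequality in that lemma. For the hole, $\sum_{x\in\tau} s_x=js'$. For any other $\tau$, we have $\sum_{x\in\tau} s_x\geq js'-j$, and \eqref{eq:meet} supplies the rest. So condition (a) of Lemma~\ref{lem:extend} holds for $f_1$ and $\Phi=\sum_xc_x\one_{W'_x}$, with $s'$ in place of $s$. Conditions (b) and (c) hold because $t$ is large; for (c) we use \eqref{eq:slack}. After another blow-up, we obtain an equivalent model $f'$ on $V'$ with $\wid(f'-\Phi)<s'$.

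The terms of $\Phi$ outside the hole have width less than $s'$. This proves (a). In case (b), the $j$ subspaces $W'_x$ of the hole have codimension at most $s'$. Their intersection lies in $B$, and is therefore zero. So linear maps $V'\to\Q^{s'}$ with these kernels combine into an isomorphism $V'\to(\Q^{s'})^j$, as required.
\end{proof}

\subsection{The induction}
\begin{proposition}\label{prop:realize}
Let $j\geq1$, and let $L$ be $(j-1)$-flexible. Let $\beta\in\Z^b$, and let $\sigma$ be a measure of order $j$ such that $\sigma-\delta_\beta$ is supported on $L$. Then, for some $s$, there is a model $f$ on a space of dimension $js$ with
\[
 f(0)=\beta,\qquad\sigma_f=\sigma,\qquad\wid f\leq s.
\]
If $\sigma$ has order $j+1$, then there is such a model with $\wid f<s$.
\end{proposition}
\begin{proof}
For each $j$, the second claim follows from the first by \eqref{eq:charge} and Proposition~\ref{prop:cross}(a). We prove the first claim by induction.

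Let $j=1$, and fix $\alpha_0\in L$. The total mass of $\sigma$ is zero, so
\[
 \sigma=\delta_\beta-\delta_{\alpha_0}+\sum_{i=1}^n\epsilon_i(\delta_{\alpha_i}-\delta_{\alpha_0})
\]
with $\alpha_i\in L$ and $\epsilon_i=\pm1$. Take distinct lines $\ell_1,\dotsc,\ell_n$ through the origin of $\Q^2$. Put $X_i=(\ell_i\setminus\{0\})\times\{0\}$ if $\epsilon_i=-1$, and $X_i=(\ell_i\setminus\{0\})\times(\Q\setminus\{0\})$ if $\epsilon_i=1$. These subsets of $\Q^3$ are disjoint, and $\chi(\one_{X_i})=\epsilon_i$. Let $f$ be $\beta$ at the origin, $\alpha_i$ on $X_i$, and $\alpha_0$ elsewhere. This model has census $\sigma$, and we may take $s=3$.

Let $j\geq2$. The second claim for $j-1$ gives a model with the required value at the origin and census, of width at most $s-1$, on a space of dimension $(j-1)s$. After a blow-up we may assume $s\geq j$, so that $(j-1)(s-1)<(j-1)s\leq j(s-1)$. Apply Proposition~\ref{prop:grow} with $s-1$ in place of $s$.
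\end{proof}

\begin{proposition}\label{prop:flexible}
If $L$ is $j$-dense, then $L$ is $j$-flexible.
\end{proposition}
\begin{proof}
The case $j=0$ is clear. Let $j\geq1$. By induction $L$ is $(j-1)$-flexible, so it remains to treat sums of exactly $j$ terms.

Fix units $c_1,\dotsc,c_j$. The measure $G\mapsto\Delta_{c_1}\dotsb\Delta_{c_j}G(0)$ has order $j$, and its value on $\langle\,\cdot\,,y\rangle^j$ is $j!\prod\langle c_i,y\rangle$. By density, some measure $\sigma$ supported on $L$ has the same two properties. Apply Proposition~\ref{prop:realize} to $\sigma$ and any $\beta\in L$. By \eqref{eq:charge}, the resulting model has charge $\prod\langle c_i,y\rangle$. Since its value at the origin is in $L$, Proposition~\ref{prop:cross}(b) gives a constructible function
\[
 h_0\colon(\Q^{s_0})^j\to L\qquad\text{with}\qquad\wid\Bigl(h_0-\sum_ic_i\one_{\{z_i=0\}}\Bigr)\leq s_0-1.
\]
There are finitely many tuples of units, so by blowing up we may use the same $s_0$ for all of them.

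Now let $\Phi=\sum_{i=1}^jc_i\one_{W_i}$ be a sum of $s$-terms on a space $V$. Put $t=\lceil s/s_0\rceil$, and choose linear maps $\phi_i\colon V\to\Q^{ts_0}$ with kernels $W_i$. Let $h$ be the pullback of $h_0^{(t)}$ along $(\phi_1,\dotsc,\phi_j)$. Then $h$ takes values in $L$. For large $s$,
\[
  \wid(h-\Phi)\leq t(s_0-1)\leq\Bigl(1-\frac1{2s_0}\Bigr)s.
\]
Finally, $G\circ h$ is a combination of indicator functions of subspaces that contain $\bigcap W_i$. So its width is at most $js$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constr}]
Choose a surjection $\pi\colon\Z^b\to\Lambda$. By Lemma~\ref{lem:lift}, the set $\pi^{-1}(L)$ is $(d-1)$-dense, and so it is $(d-1)$-flexible by Proposition~\ref{prop:flexible}. Density also gives a measure $\sigma$ of order $d$ such that $\sigma-\delta_0$ is supported on $\pi^{-1}(L)$. If $d=d_-(L)<d_+(L)$, then Lemma~\ref{lem:lift} lets us take $\sigma$ of order $d+1$. Apply Proposition~\ref{prop:realize} to $\pi^{-1}(L)$, with $j=d$ and $\beta=0$, and compose the model with $\pi$.
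\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
The upper bound is Lemma~\ref{lem:upper}. The lower bounds follow from Theorem~\ref{thm:constr} and Lemma~\ref{lem:matrices}(a). When $d=d_-(L)<d_+(L)$, the function $f$ is non-constant and has width at most $s-1$, so the exponent is at least $ds/(s-1)>d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quadratic}]
The set $L$ generates $\Lambda$. So a polynomial of degree at most $1$ that vanishes on $L\cup\{0\}$ is zero. Hence $d_+(L)\geq2$ implies $d_-(L)\geq2$. Now apply Theorem~\ref{thm:general}. If $d_+=1$, the growth is at most linear. If $d_+=2$, then $d_-=2$. If $d_+\geq3$, then either $d_-\geq3$ or $2=d_-<d_+$.
\end{proof}

To compute $d_-$ in finite groups we reduce to ordinary polynomials. A polynomial over $\F_p$ is \emph{reduced} if it has degree less than $p$ in each variable.

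\begin{lemma}\label{lem:classical}
Let $\Lambda=\prod_p\F_p^{b_p}$ be a finite product over distinct primes, and let $L\subset\Lambda$ be non-empty. Suppose a non-zero polynomial $\Lambda\to\Q/\Z$ of degree at most $j$ vanishes on $L$. Then, for one of these primes $p$, a non-zero reduced polynomial over $\F_p$ of degree at most $j$ vanishes on the projection of $L$ to $\F_p^{b_p}$.
\end{lemma}
\begin{proof}
Some integer multiple $P$ of the given polynomial is non-zero and takes values in $\frac1p\Z/\Z\cong\F_p$ for a prime $p$. Translation by $h\in\Lambda$ acts unipotently on the space of $\F_p$-valued polynomials of degree at most $j$. If the order of $h$ is coprime to $p$, it therefore acts trivially. As $P$ is not constant, $p$ is one of the primes in the product, and $P$ is a function on $\F_p^{b_p}$. On $\F_p$-valued functions on this group we have $\Delta_h^p=\Delta_{ph}=0$. So the Newton expansion of $P$ involves only $\binom x\nu$ with all $\nu_i<p$, and is a reduced polynomial.
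\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:prime} and~\ref{thm:fw}]
A non-zero univariate polynomial of degree less than $\abs L$ cannot vanish on $L$. So Lemma~\ref{lem:classical} shows that $d_-(L)=d_+(L)=\abs L$ for every non-empty $L\subset\F_p\setminus\{0\}$. Theorem~\ref{thm:prime} now follows from Theorem~\ref{thm:general}. For Theorem~\ref{thm:fw}, apply Theorem~\ref{thm:constr} to $L-\mu$ with $d=\abs L$, add the constant $\mu$ to the resulting function, and use Lemma~\ref{lem:matrices}(b). The upper bound is \eqref{eq:fw}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:typical}]
Identify the field with $\F_p^b$, where $p>d$, and choose the $k$ points of $L$ independently at random. A given non-zero polynomial of degree at most $d$ vanishes at a random point with probability at most $d/p$. We have $\binom{b+d-1}{b}\leq k<\binom{b+d}{b}$. Exposing the points one at a time, we see that two events hold with probability $1-O(1/p)$. First, the origin and the $k$ points impose independent conditions on polynomials of degree at most $d$. Then $d_+(L)\leq d$, and Lemma~\ref{lem:upper} gives the upper bound. Second, no non-zero polynomial of degree less than $d$ vanishes on $L$. Then Lemma~\ref{lem:classical}, Theorem~\ref{thm:constr} with $\Lambda=\F_p^b$, and Lemma~\ref{lem:matrices}(a) give the lower bound.
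\end{proof}

In Theorem~\ref{thm:squarefree}, a non-separating prime may make $d_-$ small. We remove its effect by a polynomial substitution. To compensate for the degree of that substitution, we make another one at each separating prime.

\begin{lemma}\label{lem:substitution}
Let $\omega\geq1$, and let $H=t_1+\dotsb+t_{\omega p}$, where $t_i=x_{i,1}x_{i,2}\dotsb x_{i,\omega}$. Let $K\subset\F_p$ have size $k$, with $1\leq k<p$. Every non-zero reduced polynomial over $\F_p$ that vanishes on $H^{-1}(K)$ has degree at least $\omega k$.
\end{lemma}
\begin{proof}
Suppose $P$ is such a polynomial of smaller degree, and let $P_0$ be its top homogeneous part. The product $P\prod_{\alpha\notin K}(H-\alpha)$ is the zero function. Since replacing $x^p$ by $x$ lowers the degree, $P_0H^{p-k}=0$ in the ring $R=\F_p[x]/(x_{i,l}^p)$.

This ring is the direct sum of the graded modules $u\F_p[t]$, where $u$ ranges over its monomials that are not divisible by any $t_i$. Choose $u$ such that $P_0$ has a non-zero component in $u\F_p[t]$. As $\deg u<\omega p$, there is an $i$ such that $u$ involves no variable of $t_i$. The module is then isomorphic to $C[t_i]/(t_i^p)$, where $C$ is the quotient of $\F_p[t_{i'}:i'\neq i]$ by powers $t_{i'}^{a_{i'}}$ with $a_{i'}\leq p$. Since $H^p=\sum t_{i'}^p$, the change of variable from $t_i$ to $H$ identifies this with $C[H]/(H^p)$. There every element killed by $H^{p-k}$ is a multiple of $H^k$. So the chosen component of $P_0$ has degree at least $\omega k$, a contradiction.
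\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:squarefree}]
The upper bound in (a) is \eqref{eq:fw}. For the lower bounds, put $K=L-\mu$ and $K_p=K\bmod p$. We may assume that $D$ is a positive integer. In both cases $\abs{K_p}\geq D$ for every separating $p$.

For each $p\mid m$ we choose a polynomial map $H_p\colon\F_p^{b_p}\to\F_p$ of degree at most $m$ with $H_p(0)=0$. If $p$ is separating, we take the polynomial of Lemma~\ref{lem:substitution} with $\omega=m$. Otherwise $0\in K_p$, and we take $b_p=1$ and any map with image $K_p$ that fixes $0$. Together these form a map $H$ from $\Lambda=\prod_{p\mid m}\F_p^{b_p}$ to $\Z/m\Z$. Put $K'=H^{-1}(K)$, and note that $0\notin K'$.

The image of each $H_p$ contains $K_p$. So the projection of $K'$ to $\F_p^{b_p}$ is $H_p^{-1}(K_p)$, which is everything when $p$ is not separating. By Lemmas~\ref{lem:classical} and~\ref{lem:substitution}, $d_-(K')\geq mD$. Theorem~\ref{thm:constr} gives a function $f$ of width at most $s$ on a space of dimension $mDs$, with $f(0)=0$ and all other values in $K'$. Each $\F_p$-component of $H\circ f$ is a polynomial of degree at most $m$ in functions of width at most $s$. Hence $\mu+H\circ f$ has width at most $ms$. It equals $\mu$ at the origin and lies in $L$ elsewhere. Lemma~\ref{lem:matrices}(b) completes the proof.
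\end{proof}

\section{Remarks and open problems}
\begin{itemize}
\item Theorem~\ref{thm:general} does not determine the exponent when $d_-(L)<d_+(L)$. A small example is $L=\{1,3,4\}\subset\Q$. The polynomial $x(x-1)/3$ shows that $d_-=2$. Every polynomial of degree at most $2$ satisfies $P(0)=2P(1)-2P(3)+P(4)$, so $d_+=3$. Thus $N(r,L)$ lies between $\Omega(r^{2+\varepsilon})$ and $O(r^3)$. I do not know whether $N(r,L)=\Theta(r^{d_+(L)})$ holds in general, or even in this case.

\item What is the analogue of Theorem~\ref{thm:squarefree} for prime powers? Theorem~\ref{thm:constr} applies to every modulus, but the two invariants can differ. The substitution used above helps only at primes that do not separate $\mu$ from $L$.

\item The proof blows up the space many times. So the implicit constants in the lower bounds are very small, and the uniformity $k$ in Theorem~\ref{thm:fw} is very large. It would be interesting to find the least $k$ for which that theorem holds, and to decide whether the constant in Theorem~\ref{thm:prime} can be bounded below in terms of $\abs L$ alone.
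\end{itemize}

\end{document}
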